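# An inverse theorem for $k$-wise correlations over pairwise-connected distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a pairwise-connected distribution on a product of $k$ finite alphabets. We prove that bounded functions with large $k$-wise correlation under $\mu^{\otimes n}$ correlate with a low-degree function times a nilsequence of degree $k-2$ and bounded complexity. This answers, qualitatively and for every $k$, a question of Bhangale, Khot, Liu and Minzer, who settled the case $k=3$. We also prove a converse, and show that nilsequences cannot be replaced by polynomial phases. The main tool is the Candela–Szegedy structure theorem for cubic couplings.

## 1. Introduction

Let $\mu$ be a distribution on a product $\Sigma_1\times\dots\times\Sigma_k$ of finite sets, with marginals $\mu_j$ of full support. It is *pairwise-connected* if the bipartite graph $\operatorname{supp}\mu_{ij}$ on $\Sigma_i\sqcup\Sigma_j$ is connected for all $i\ne j$. Which 1-bounded functions $f_j:\Sigma_j^n\to\mathbb C$ satisfy
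$$\Big|\mathbb E_{(x_1,\dots,x_k)\sim\mu^{\otimes n}}\,f_1(x_1)\cdots f_k(x_k)\Big|\ge\varepsilon \tag{1}$$
with $\varepsilon$ independent of $n$?

This problem is raised in [BKLM7] and is Question 2.6 of Minzer's survey [Mi]. It is central to the study of approximability of satisfiable constraint satisfaction problems. Its setting includes the Gowers norms on $\mathbb F_p^n$.

A function on $\Sigma^n$ with values in an abelian group has *degree at most $D$* if it is a sum of functions that each depend on at most $D$ coordinates. The best previous results are these.

- If $\mu$ has no Abelian embedding, then $f_1$ correlates with a low-degree function. This is due to Bhangale, Khot, Liu and Minzer [BKLM7], extending Mossel [Mo].
- If $k=3$ and $\mu$ is pairwise-connected, then $f_1$ correlates with a low-degree function times a product function $\prod_iP_i(x_i)$. This is proved in [BKLM6], extending Bhangale, Khot and Minzer [BKM].
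- For $k\ge4$, the same conclusion holds if in addition the marginal on the first $k-1$ coordinates has no Abelian embedding [BKLM7].
- For linear patterns over $\mathbb F_p$, the inverse theorem for the Gowers norms applies [TZ].

To my knowledge, the general case was open for every $k\ge4$.

### Results

A *filtered nilmanifold of degree at most $s$* is a quotient $G/\Gamma$ of a Lie group by a discrete subgroup, together with closed subgroups $G=G_0=G_1\ge\dots\ge G_{s+1}=\{1\}$. We require that $[G_i,G_j]\subset G_{i+j}$ and that $\Gamma\cap G_i$ is cocompact in $G_i$.

Call $g:\Sigma^n\to G$ *polynomial* if it is a finite pointwise product of maps each of which, for some $r$, depends on at most $r$ coordinates and takes values in $G_r$. We call $x\mapsto F(g(x)\Gamma)$ a *nilsequence*.

**Theorem 1.** *Let $k\ge3$ and $\alpha,\varepsilon>0$. There are $\delta>0$, $D\in\mathbb N$, a filtered nilmanifold $G/\Gamma$ of degree at most $k-2$, and a smooth $F:G/\Gamma\to[-1,1]$, depending only on $k,\alpha,\varepsilon$, with the following property.*

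*Suppose that every atom of $\mu$ has mass at least $\alpha$, and that $\operatorname{supp}\mu_{1j}$ is connected for $j=2,\dots,k$. If 1-bounded functions satisfy (1), then there are a polynomial $g:\Sigma_1^n\to G$ and a real function $L$ of degree at most $D$, with $\|L\|_2\le1$, such that*
$$\big|\mathbb E_{x\sim\mu_1^{\otimes n}}\,f_1(x)\,L(x)\,F(g(x)\Gamma)\big|\ge\delta. \tag{2}$$

For pairwise-connected $\mu$ this applies to every $f_j$. The proof uses compactness and, unlike [BKLM6, BKLM7], gives no explicit bounds.

We deduce Theorem 1 from an inverse theorem for cube averages. Let $(\Sigma,\nu)$ be a finite probability space with all atoms of mass at least $\alpha$. Random points of $\Sigma^n$ have law $\nu^{\otimes n}$. Write $x[I\leftarrow y]$ for $x$ with its coordinates in $I$ replaced by those of $y$.

Let $\mathbf t=(t_1,\dots,t_d)$ have positive entries with sum at most 1. Independently put each $i\in[n]$ into the *block* $I_j$ with probability $t_j$, and otherwise into no block. For independent random $x,y$, set
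$$x_v=x[I_v\leftarrow y],\qquad I_v=\bigcup_{j:\,v_j=1}I_j,\qquad v\in\{0,1\}^d. \tag{3}$$
We call $(x_v)$ a *$\mathbf t$-cube*, or a *$(d,t)$-cube* if all $t_j=t$. For real $f$, put $\Lambda_{d,t}(f)=\mathbb E\prod_vf(x_v)$. The quantity $\Lambda_{2,1/2}$ is the fourth power of the swap norm of [BKLM6].

**Theorem 2.** *Let $s\ge1$, $d=s+1$ and $f:\Sigma^n\to[-1,1]$.*

*(i) If $\Lambda_{d,t}(f)\ge\varepsilon$, then $f$ satisfies (2) with $G/\Gamma$ of degree at most $s$. Here $\delta,D,G/\Gamma,F$ depend only on $s,\alpha,t,\varepsilon$.*

*(ii) Conversely, if $f$ satisfies (2) with $G/\Gamma$ of degree at most $s$, then $\Lambda_{d,1/(2d)}(f)\ge\varepsilon'$, where $\varepsilon'>0$ depends only on $s,\delta,D,G/\Gamma,F$.*

The average $\Lambda_{d,t}(f)$ is itself a $2^d$-wise correlation over a pairwise-connected distribution. So every obstruction allowed by Theorem 1 occurs for some arity. The next result shows that, for $k=8$, polynomial phases of any bounded degree are not enough. Write $e(\theta)=e^{2\pi i\theta}$ and $\mathbb T=\mathbb R/\mathbb Z$.

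**Theorem 3.** *There are $f_n:\{0,1\}^n\to[-1,1]$ with $\liminf\Lambda_{3,1/6}(f_n)>0$ under the uniform measure, such that for every $D$,*
$$\sup_{L,P}|\mathbb E\,f_n\,L\,e(P)|\to0 .$$
*Here $L$ and $P:\{0,1\}^n\to\mathbb T$ have degree at most $D$, and $\|L\|_2\le1$.*

### Method

The key idea of Candela and Szegedy [CS1] is that consistent measures on cubes force nilspace structure, even when no group is present. Our cubes are not consistent, because a diagonal of a $(t_1,t_2)$-cube has parameter $t_1+t_2$. We show that consistency appears in the limit $n\to\infty$ followed by $\mathbf t\to0$. This yields an approximate morphism from $\Sigma^n$ to a nilspace. We then correct it to an exact morphism on each piece of a noise-stable partition.

The scheme of a structure theorem followed by a stability theorem comes from [CS2]. Other borrowed ideas are credited where they are used.

## 2. Tools

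### Product spaces

A random set *of density $p$* contains each element of $[n]$ independently with probability $p$. Random sets are independent of random points. The subcube through $x$ with free coordinates $I$ is denoted $Q(I,x)$.

Let $f=\sum_Sf_S$ be the Efron–Stein decomposition, and let $T_tf=\sum_S(1-t)^{|S|}f_S$. For any map $\lambda$ on $\Sigma^n$, put
$$\operatorname{sens}_t(\lambda)=\mathbb P(\lambda(x_0)\ne\lambda(x_1)),$$
where $(x_0,x_1)$ is a $(1,t)$-cube. This equals $1-\sum_E\langle1_E,T_t1_E\rangle$, summed over the level sets $E$ of $\lambda$, so it is nondecreasing in $t$.

Hypercontractivity [O, Ch. 10] gives $\gamma=\gamma(\alpha,t)>0$ such that
$$\mathbb P(x_0\in E,\ x_1\in E)\le\mathbb P(E)^{1+\gamma} \tag{4}$$
for every set $E$ and every $(1,t')$-cube with $t'\ge t$. Summing over level sets gives
$$\mathbb P(x\text{ lies in a level set of }\lambda\text{ of measure}<\kappa)\le\operatorname{sens}_t(\lambda)+\kappa^\gamma. \tag{5}$$

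For fixed blocks $I=(I_1,\dots,I_d)$, let $\Box_I(f)=\mathbb E_{x,y}\prod_vf(x_v)$. The Gowers–Cauchy–Schwarz inequality for box norms states that
$$\Big|\mathbb E_{x,y}\prod_vf_v(x_v)\Big|\le\prod_v\Box_I(f_v)^{1/2^d}. \tag{6}$$

We also use *monotonicity*: $\Box_I(f)$ does not decrease when a block $I_j$ is shrunk. To see this, fix the variables in the other blocks and put $H=\prod_{v_j=0}f(x_v)$. The remaining average is
$$\big\|\mathbb E(H\mid\text{coordinates outside }I_j)\big\|_2^2, \tag{7}$$
and $H$ does not involve the choice of $I_j$. The same holds for complex $f$, with conjugates at odd vertices.

### Nilspaces

A *cube morphism* is a map $\{0,1\}^l\to\{0,1\}^m$ each of whose coordinates has the form $0$, $1$, $v_i$ or $1-v_i$. A compact nilspace $X$ has closed sets of cubes $C^m(X)\subset X^{\{0,1\}^m}$. These contain the constant maps and are preserved by composition with cube morphisms. We use the following facts from the theory of Antolín Camarena and Szegedy, as presented in [C1, C2].

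**(N1)** If $(q_0,q_1)$ and $(q_2,q_1)$ are cubes, written as pairs of opposite faces, then so is $(q_0,q_2)$ [C1, §3.1]. In an $s$-step nilspace, each vertex of an $(s+1)$-cube is determined by the others.

**(N2)** An $s$-step compact nilspace $X$ has an $(s-1)$-step factor $\pi:X\to X^-$, whose cubes are the images of the cubes of $X$. The fibres of $\pi$ are the orbits of a free continuous action of a compact abelian group $Z_s$. For $q\in C^m(X)$ and $z:\{0,1\}^m\to Z_s$, the map $q+z$ is a cube exactly when the alternating sum of $z$ over every $(s+1)$-face vanishes. A 0-step nilspace is a point. See [C1, Theorem 3.2.19] and [C2, §2.1].

We call $X$ *CFR* (compact of finite rank) if the groups $Z_1,\dots,Z_s$ obtained by iterating (N2) are Lie groups.

**(N3)** Every $s$-step compact nilspace is an inverse limit of $s$-step CFR nilspaces. There are countably many CFR nilspaces up to isomorphism [C2, Theorems 2.7.3 and 2.6.1].

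**(N4)** A filtered nilmanifold of degree at most $s$ is an $s$-step compact nilspace. Its cubes are the maps $v\mapsto g(v)\Gamma$, where $g$ is a product of maps equal to an element of $G_r$ on a face of codimension $r$ and to the identity elsewhere. Every $s$-step CFR nilspace admits a continuous injective cube-preserving map into such a nilmanifold [CGS, Theorem 1.1].

The recent embedding theorem in (N4) is used only at the very end, to replace a nilspace by a nilmanifold.

We give each compact nilspace a metric $\rho\le1$, and use maximum metrics on products. For $s$-step $X$ and $q\in X^{\{0,1\}^{s+1}}$, let $\operatorname{def}(q)$ be the distance from $q$ to $C^{s+1}(X)$. For $\varphi:\Sigma^n\to X$, put
$$\operatorname{def}_\tau(\varphi)=\mathbb E\operatorname{def}\big((\varphi(x_v))_v\big),$$
the average being over an $(s+1,\tau)$-cube.

### The Candela–Szegedy theorem

Let $(Y_u)$ be random variables with values in a finite set, indexed by the finitely supported 0–1 sequences. They are *cubic exchangeable* if, for each $m$, the law of $(Y_{\phi(v)})_{v\in\{0,1\}^m}$ is the same for all injective cube morphisms $\phi$.

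Split $\mathbb N$ into two infinite sets, write $u=(w,v)$ accordingly, and put $\mathbf Y_v=(Y_{w,v})_w$. Let $V$ be the product space in which $\mathbf Y_v$ takes values. For a cubic exchangeable process, the following hold.

**(CS1)** The law of $(\mathbf Y_v)_v$ is a measurable mixture of laws $\mathbb P_\omega$ that are cubic couplings on $V$. There is a Borel function $\omega(\cdot)$ on $V$ such that, almost surely, $\omega(\mathbf Y_v)$ equals the mixing parameter for every $v$ [CS1, Propositions 6.10 and 6.13 and their proofs].

**(CS2)** Under a cubic coupling, all $\mathbf Y_v$ have the same law. For each $s$, there is a Borel map $\sigma$ from $V$ to an $s$-step compact nilspace such that $(\sigma(\mathbf Y_v))_{v\in\{0,1\}^{s+1}}$ is almost surely a cube. Moreover, for bounded $r$, the average $\mathbb E\prod_{v\in\{0,1\}^{s+1}}r(\mathbf Y_v)$ is unchanged when $r$ is replaced by $\mathbb E(r\mid\sigma)$ [CS1, Theorem 4.2].

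## 3. Theorem 2(i) implies Theorem 1

Put $d=k-1$ and $\nu=\mu_1$. Either the real or the imaginary part $f$ of $f_1$ satisfies (1) with $\varepsilon/2$. Since $L$ and $F$ are real, it suffices to prove (2) for $f$.

Fix a partition $[n]=I_2\cup\dots\cup I_k$. View $(x_1,\dots,x_k)$ as an array with $n$ independent columns. For each $j\ge2$, condition on the restriction of $x_j$ to $I_j$. The $d$ groups of columns remain independent, and $f_j$ no longer depends on the group $I_j$.

Apply Cauchy–Schwarz $d$ times, duplicating the group $I_j$ to eliminate $f_j$. Averaging over the conditioning and using Jensen's inequality gives
$$(\varepsilon/2)^{2^d}\le\mathbb E\prod_vf(x_v). \tag{8}$$
Here $x_v$ is formed from two points $x,y$ as in (3). The coordinate pairs of $(x,y)$ are independent. On $I_j$, each pair is a stationary step of the Markov chain $K_j$ that moves from $\Sigma_1$ to $\Sigma_j$ and back according to $\mu_{1j}$.

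The operator $K_j$ is positive semidefinite on $L^2(\nu)$. It is irreducible by hypothesis, has at most $1/\alpha$ states, and has nonzero transition probabilities at least $\alpha^2$. Its spectral gap is therefore at least some $\beta=\beta(\alpha)\in(0,1]$. Thus $0\le K_j\le T_\beta$ as operators in one coordinate, and hence $K_j^{\otimes I_j}\le T_\beta^{\otimes I_j}$.

With the variables outside $I_j$ fixed, the average in (8) has the form $\langle H,K_j^{\otimes I_j}H\rangle$. So we may replace the $K_j$ by $T_\beta$, one at a time, without decreasing it. Averaging over a uniformly random partition gives
$$\Lambda_{d,\beta/d}(f)\ge(\varepsilon/2)^{2^d},$$
and Theorem 2(i) applies. ∎

## 4. Constructing an approximate morphism

In this section we consider a sequence of spaces $(\Sigma_i,\nu_i)^{n_i}$ and fix a nonprincipal ultrafilter on the indices. Limits in $i$, and the phrase "for most $i$", refer to this ultrafilter. We often omit the index $i$.

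Let $h_i:\Sigma_i^{n_i}\to W$, where $W\subset[-1,1]$ is a fixed finite set. Let $\mathcal P_{m,\mathbf t}$ be the limit in $i$ of the law of $(h_i(x_v))_v$ on an $m$-dimensional $\mathbf t$-cube.

**Lemma 4.** *As $\max_jt_j\to0$, with no restriction on the ratios of the $t_j$, the laws $\mathcal P_{m,\mathbf t}$ converge to a law $\mathcal P_m$. The $\mathcal P_m$ are the marginals of a cubic exchangeable process.*

*Proof.* Fix $a\in W^{\{0,1\}^m}$, and let $f_v$ be the indicator of $\{h=a_v\}$. For $p,q,v\in\{0,1\}^m$, let $[p,q,v]$ have $j$th entry $p_j$ if $v_j=0$, and $q_j$ if $v_j=1$. For $J\subset[m]$, define
$$M_J(\mathbf t)=\lim_i\sum_{p,q:\ p|_J=q|_J}\mathbb E\prod_vf_{[p,q,v]}(x_v).$$

We claim that $M_J$ is nonincreasing in each $t_j$. Fix $p_l,q_l$ for $l\ne j$, the other blocks, and the variables in those blocks. For $c\in\{0,1\}$, let $H_c$ be the product over the face $v_j=0$ when $p_j=c$.

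If $j\in J$, the sum over $p_j=q_j$ is the sum of the quantities (7) for $H_0$ and for $H_1$. If $j\notin J$, the sum over $p_j,q_j$ is (7) for $H_0+H_1$. In both cases shrinking $I_j$ cannot decrease it, which proves the claim.

Being bounded and monotone in every variable, $M_J(\mathbf t)$ converges to its supremum as $\mathbf t\to0$.

In the alternating sum $\sum_J(-1)^{|J|}M_J$, only the pairs with $p_j\ne q_j$ for all $j$ survive. The law of a $\mathbf t$-cube is invariant under reflections, so
$$\sum_J(-1)^{|J|}M_J(\mathbf t)=2^m\,\mathcal P_{m,\mathbf t}(a).$$
This proves convergence.

Now compose a $\mathbf t$-cube with an injective cube morphism $\phi:\{0,1\}^l\to\{0,1\}^m$. The result is a $\mathbf t'$-cube, where $t'_r$ is the sum of the $t_j$ over the coordinates $j$ of $\phi$ that involve $v_r$. Since $\mathbf t'\to0$ as $\mathbf t\to0$, the map $\phi$ pulls $\mathcal P_m$ back to $\mathcal P_l$. Kolmogorov's extension theorem completes the proof. ∎

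Fix $s\ge1$ and $d=s+1$. Let $\mathcal F$ be a countable family of pairs $(X,F)$, in which $X$ runs over the $s$-step CFR nilspaces and $F$ runs over a uniformly dense set of continuous functions $X\to[-1,1]$.

Finitely many pairs $(X_1,F_1),\dots,(X_r,F_r)$ can be *combined* into one. Take $X=X_1\times\dots\times X_r\times\mathbb Z/(r+1)\mathbb Z$, with the usual cubes on the last factor. Set $F(a_1,\dots,a_r,j)=F_j(a_j)$ for $j\ne0$, and $F=0$ for $j=0$.

Form $\mathbf Y_v$ from the process in Lemma 4. Call a map on $V$ *finitary* if it depends on finitely many coordinates.

**Lemma 5.** *For every $\theta>0$ there are an $s$-step CFR nilspace $X$ and a continuous $F:X\to[-1,1]$ with the following property. For every $\eta>0$, some finitary $\Phi:V\to X$ satisfies*
$$\mathbb E\operatorname{def}\big((\Phi(\mathbf Y_v))_{v\in\{0,1\}^d}\big)<\eta,\qquad\mathbb E\prod_{v\in\{0,1\}^d}\big(Y_{0,v}-F(\Phi(\mathbf Y_v))\big)<\theta. \tag{9}$$

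*Proof.* Both expectations are continuous under convergence in probability of $\Phi$. So it is enough to find a Borel $\Phi$. Such a map can then be replaced by a finitary one with values in a fixed countable dense subset of $X$.

Say that $(X,F)\in\mathcal F$ *suits* $\omega$ if, for every $\eta$, (9) can be achieved under $\mathbb P_\omega$ with $\theta/2$ in place of $\theta$. Only countably many $\Phi$ and $\eta$ need be considered, so this condition is measurable in $\omega$.

Almost every $\omega$ is suited by some pair. Indeed, take $\sigma$ from (CS2) for $\mathbb P_\omega$. By (N3), the conditional expectation of $Y_{0,0}$ given $\sigma(\mathbf Y_0)$ can be approximated arbitrarily well in $L^1$ by $F(\xi(\sigma(\mathbf Y_0)))$. Here $(X,F)\in\mathcal F$, and $\xi$ is a continuous cube-preserving map to $X$. The map $\Phi=\xi\circ\sigma$ has zero defect, and (CS2) makes the second expectation as small as we wish.

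Choose finitely many pairs that between them suit all $\omega$ outside a set of measure $2^{-2^d}\theta/4$, and combine them into $(X,F)$.

Given $\eta$ and $\mathbf y\in V$, take the first index $j$ that suits $\omega(\mathbf y)$, and the first map $\Phi_j$ that witnesses this for $\eta$. Let $\Phi(\mathbf y)$ have last coordinate $j$, have $j$th coordinate $\Phi_j(\mathbf y)$, and have fixed base points elsewhere. If no index suits $\omega(\mathbf y)$, use base points and last coordinate 0.

By (CS1), the same choices are made at all vertices $v$. Integrating over $\omega$ gives (9). ∎

**Proposition 6.** *Let $f_i:\Sigma_i^{n_i}\to[-1,1]$ satisfy $\Lambda_{d,t}(f_i)\ge\varepsilon$. There are an $s$-step CFR nilspace $X'$ and a continuous $F':X'\to[-1,1]$ with the following property. For every $\eta>0$ there is $\tau\in(0,1/d]$ such that, for most $i$, some $\varphi:\Sigma_i^{n_i}\to X'$ satisfies*
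$$\mathbb E\,f_i\cdot(F'\circ\varphi)\ge\varepsilon/4,\qquad\operatorname{def}_\tau(\varphi)\le\eta .$$

*Proof.* By monotonicity we may assume $t\le1/(2d)$. Put $\varepsilon_1=\varepsilon/2^{d+2}$. Round $f_i$ to a function $h_i$ with values in a fixed finite subset of $[-1,1]$, so that $|f_i-h_i|\le\varepsilon_1$. Then
$$\mathbb E\,f(x)\prod_{v\ne0}h(x_v)\ge3\varepsilon/4. \tag{10}$$

Apply Lemma 5 with $\theta=\varepsilon_1^{2^d}$ to get $X$ and $F$. Let $X'$ be the product of copies of $X$ indexed by $v\ne0$, and let $F'$ be the product of the corresponding copies of $F$. Given $\eta$, choose $\Phi$ satisfying (9) with $\varepsilon_1\eta$ in place of $\eta$. Say that $\Phi$ depends only on the coordinates $w\in\{0,1\}^m$.

Take a $(d,t)$-cube with blocks $I_j$ and points $x,y$. Inside each $I_j$, choose disjoint sets $A_{j,1},\dots,A_{j,m},I'_j$, assigning the elements of $I_j$ independently, with probability $\tau/t$ for each set. Let $z$ be a further independent point. Define $\varphi_j:\Sigma^n\to X$ by
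$$\varphi_j(p)=\Phi\Big(\big(h(p[\textstyle\bigcup_{l:\,w_l=1}A_{j,l}\leftarrow z])\big)_{w\in\{0,1\}^m}\Big).$$

Suppose that $(p_u)$ is a $d$-dimensional cube whose blocks avoid $A_{j,1},\dots,A_{j,m}$. Suppose also that the joint assignment to these $m+d$ sets is i.i.d. over coordinates, and that the two points defining $(p_u)$ are independent of $z$ and of the sets. Then the points queried in computing all the $\varphi_j(p_u)$ form an $(m+d)$-dimensional cube.

We use this observation for finitely many parameter vectors, with all entries in $(0,\tau]$. By Lemma 4, if $\tau$ is small enough, then for most $i$ both inequalities in (9) hold with $h(p_u)$ and $\varphi_j(p_u)$ in place of $Y_{0,u}$ and $\Phi(\mathbf Y_u)$.

For each $v\ne0$, choose $j(v)$ with $v_{j(v)}=1$. Define the random map
$$\varphi(p)=\big(\varphi_{j(v)}(p[I_v\leftarrow y])\big)_{v\ne0}.$$

*Correlation.* Put $r_j=h-F\circ\varphi_j$. Monotonicity and the observation give
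$$\mathbb E\,\Box_I(r_j)\le\mathbb E\,\Box_{I'}(r_j)<\theta .$$
In (10), replace each $h(x_v)$ in turn by $F(\varphi_{j(v)}(x_v))$. Apply (6) with all the sets and $z$ fixed, and then Jensen's inequality. Each replacement costs at most $\varepsilon_1$. So the expected correlation of $f$ with $F'\circ\varphi$ is at least $\varepsilon/2$. Hence this correlation is at least $\varepsilon/4$ with probability at least $\varepsilon/4$.

*Defect.* Let $(p_u)$ be an independent $(d,\tau)$-cube with blocks $J_l$. Then $(p_u[I_v\leftarrow y])_u$ is a cube with blocks $J_l\setminus I_v$, each of density $\tau(1-|v|t)>0$. These blocks avoid the sets $A_{j(v),l}\subset I_v$. The observation gives
$$\mathbb E\operatorname{def}_\tau(\varphi)<2^d\varepsilon_1\eta=\varepsilon\eta/4.$$
So $\operatorname{def}_\tau(\varphi)>\eta$ with probability less than $\varepsilon/4$, and some choice of $\varphi$ has both required properties. ∎

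## 5. Approximate polynomials

In this section $Z$ is $\mathbb T$ or a finite subgroup of $\mathbb T$. Put $\|z\|=|e(z)-1|$, and $\|u\|_2^2=\mathbb E\|u(x)\|^2$ for $u:\Sigma^n\to Z$. Let $\mathrm{Poly}_s$ be the compact group of $Z$-valued functions of degree at most $s$, with $\mathrm{Poly}_{-1}=\{0\}$.

On a $(d,t)$-cube, define
$$\partial u=\sum_v(-1)^{|v|}u(x_v),\qquad\Delta_{d,t}(u)=\big(\mathbb E\|\partial u\|^2\big)^{1/2}.$$
In particular $\Delta_{0,t}(u)=\|u\|_2$. Adding an element of $\mathrm{Poly}_{d-1}$ does not change $\partial u$. By monotonicity for $e(u)$, shrinking blocks does not increase $\mathbb E\|\partial u\|^2$.

Fix a symbol $o\in\Sigma$. Each $P\in\mathrm{Poly}_s$ has a unique expansion $\sum_{|S|\le s}c_S(x_S)$ in which $c_S$ vanishes whenever one of its arguments is $o$. Put $\operatorname{top}P=(c_S)_{|S|=s}$. The restriction of $P$ to $Q(I,x)$ has top coefficients $(c_S)_{S\subset I,\,|S|=s}$. For any such family $c$, write
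$$|c|_I^2=\sum_{S\subset I,\ |S|=s}\ \sum_{a\in\Sigma^S}\|c_S(a)\|^2,\qquad|c|=|c|_{[n]}.$$

The next lemma is an $L^2$ version of low-degree testing over grids. The use of small-set expansion at small distances follows the Hamming-distance theory; see [ASS].

**Lemma 7.** *Let $d=s+1\ge1$ and $0<t\le1/d$. There is $C=C(\alpha,d,t,Z)$ such that:*

*(a) $\operatorname{dist}(u,\mathrm{Poly}_s)\le C\Delta_{d,t}(u)$ for all $u$, where the distance is taken in $\|\cdot\|_2$;*

*(b) if $s\ge1$, $P\in\mathrm{Poly}_s$ and $\|P\|_2\le1/C$, then $|\operatorname{top}P|\le C\|P\|_2$;*

*(c) if $s\ge1$ and $P\in\mathrm{Poly}_s$, then $\Delta_{s,1/s}(P)\le C|\operatorname{top}P|$.*

*Proof.* Write $\Delta=\Delta_{d,t}$. We first find $c_0,C_0>0$ such that, whenever $\|u\|_2\le c_0$, some $R\in\mathrm{Poly}_s$ satisfies
$$\|u-R\|_2\le\tfrac12\|u\|_2+C_0\Delta(u),\qquad|\operatorname{top}R|\le C_0\|u\|_2. \tag{11}$$

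Suppose $Z$ is finite, and let $p=\mathbb P(u\ne0)$, which is comparable to $\|u\|_2^2$. By (4), with probability at least $p-2^dp^{1+\gamma}\ge p/2$, the function $u$ is nonzero at $x_0$ and at no other vertex. Thus $\|u\|_2=O(\Delta(u))$, and $R=0$ works.

Suppose $Z=\mathbb T$, and lift $u$ to a real function $\tilde u$ with $|\tilde u|\le1/2$. The set $E=\{|\tilde u|>2^{-d-2}\}$ has measure $O(\|u\|_2^2)$. Unless two vertices lie in $E$, we have $|\partial\tilde u|\le3/4$, and hence $|\partial\tilde u|\le\|\partial u\|$. By (4),
$$\mathbb E|\partial\tilde u|^2\le\Delta(u)^2+O(\|u\|_2^{2+2\gamma}).$$
On the other hand, the Efron–Stein decomposition gives
$$\mathbb E|\partial\tilde u|^2=2^d\sum_S\mathbb P(S\text{ meets every block})\,\mathbb E\tilde u_S^2\ \ge\ t^d\sum_{|S|>s}\mathbb E\tilde u_S^2.$$
So $R=\sum_{|S|\le s}\tilde u_S \bmod 1$ satisfies the first bound in (11) when $c_0$ is small. Each value of its top coefficient at $S$ is an alternating sum of $2^s$ values of $\tilde u_S$, and these values are $O((\mathbb E\tilde u_S^2)^{1/2})$. Parseval's identity gives the second bound.

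(a) Write $\operatorname{dist}(u)$ for the distance to $\mathrm{Poly}_s$. Applying (11) to $u$ minus a closest polynomial shows that
$$\operatorname{dist}(u)\le c_0\quad\Longrightarrow\quad\operatorname{dist}(u)\le2C_0\Delta(u). \tag{12}$$

We induct on $d$; statement (a) is trivial for $d=0$. For fixed $d$, we prove by induction on $n$ that $\Delta(u)\le\eta_0$ implies $\operatorname{dist}(u)\le2C_0\Delta(u)$, with $\eta_0$ chosen below. The case $n=0$ is trivial.

Let $u_a$ be the restriction of $u$ obtained by setting the last coordinate to $a$. Removing $n$ from all blocks gives $\mathbb E_a\Delta(u_a)^2\le\Delta(u)^2$. Choose $b$ with $\Delta(u_b)\le\Delta(u)$. By induction on $n$, the function $u_b$ is within $2C_0\Delta(u)$ of some $P\in\mathrm{Poly}_s$.

Condition on $n\in I_d$, and on the last coordinates of $(x,y)$ being $(a,b)$. Do the same with $(b,b)$. Both events have probability at least $t\alpha^2$. When the two expressions for $\partial u$ are subtracted, the faces $v_d=1$ cancel. Therefore
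$$\Delta_{d-1,t}(u_a-u_b)\le2(t\alpha^2)^{-1/2}\Delta(u).$$

By induction on $d$, the function $u_a-u_b$ is within $C_1\Delta(u)$ of some $P_a\in\mathrm{Poly}_{s-1}$, with $C_1$ independent of $n$ and $\eta_0$. The function $(x,a)\mapsto P(x)+P_a(x)$ has degree at most $s$. Hence $\operatorname{dist}(u)\le(2C_0+C_1)\Delta(u)$.

Take $\eta_0=c_0/(2C_0+C_1)$. Then (12) closes the induction. If $\Delta(u)>\eta_0$, statement (a) holds trivially with $C=2/\eta_0$.

(b) Since $\Delta(P)=0$, we can iterate (11), halving the norm at each step. The remainders tend to 0 pointwise, so their top coefficients do too. Summing gives $|\operatorname{top}P|\le2C_0\|P\|_2$.

(c) Fix the $s$ blocks. Only the terms $c_S$ for which $S$ meets each block exactly once contribute to $\partial P$. Lift these to real functions $\tilde c_S$ of least absolute value.

The variables $\partial\tilde c_S$ are orthogonal. Indeed, exchanging $x$ and $y$ at a coordinate in $S\setminus S'$ changes the sign of $\partial\tilde c_S$ and fixes $\partial\tilde c_{S'}$. Summing their second moments proves (c). ∎

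**Conventions.** In the next two propositions, $o(1)$ is a quantity that tends to 0 as $\eta\to0$, at a rate depending only on $\alpha$, $d$ and the target group or nilspace. In particular, **the rate is independent of $\tau$ and $n$**. "With high probability" (w.h.p.) means with probability $1-o(1)$.

A map $\lambda$ on $\Sigma^n$ is *stable* if $\operatorname{sens}_t(\lambda)=o(1)$ for some $t>0$ depending only on $\eta$, $\tau$ and those fixed data. A function of boundedly many stable maps is stable.

**Proposition 8.** *Let $d\ge1$ and $0<\tau\le1/d$. If $\Delta_{d,\tau}(u)\le\eta$, then there is a stable map $x\mapsto P_x\in\mathrm{Poly}_{d-1}$ such that $\|u(x)-P_x(x)\|=o(1)$ w.h.p.*

*Proof.* For $d=1$, cut $\mathbb T$ into equal arcs of length about $\sqrt\eta$, rotated at random. For some rotation, the arc containing $u(x)$ has $\operatorname{sens}_\tau=O(\sqrt\eta)$. Let $P_x$ be a fixed element of $Z$ in that arc.

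Now let $s=d-1\ge1$, and assume the result for $d-1$.

**Step 1: local polynomials.** Let $P_{I,x}$ be a closest polynomial of degree at most $s$ to $u$ on $Q(I,x)$. Choose it to depend only on $I$ and on $x$ outside $I$. Put $c_{I,x}=\operatorname{top}P_{I,x}$.

If $I$ has density $p\le2\tau$, then Lemma 7(a) with $t=1/d$ gives
$$\mathbb E\|u(x)-P_{I,x}(x)\|^2\le C^2\Delta_{d,p/d}(u)^2\le C^2\eta^2. \tag{13}$$
Let $I\subset J$ be random sets of densities at most $2\tau$. By (13), the mean squared distance between $P_{I,x}$ and $P_{J,x}$ on $Q(I,x)$ is $O(\eta^2)$. Lemma 7(b) gives
$$|c_{I,x}-c_{J,x}|_I=o(1)\quad\text{w.h.p.} \tag{14}$$

**Step 2: gluing at a fixed point.** This step is an $\ell^2$ analogue of the agreement theorem of Dinur, Filmus and Harsha [DFH]. We construct families $c_x$, indexed by all $s$-subsets of $[n]$, and $p_0=p_0(\eta,\tau)\in(0,\tau]$, such that
$$|c_{A,x}-c_x|_A=o(1)\quad\text{w.h.p., uniformly for random }A\text{ of density at most }p_0. \tag{15}$$

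We use an elementary fact. Let $\xi$ be a finitely supported random element of a compact metric space. Let $c$ be the centre of a smallest closed ball containing $\xi$ with probability at least $1/2$. If $\mathbb P(\mathcal E)\ge3/4$, then every point $b$ satisfies
$$\operatorname{dist}(b,c)^2\le20\,\mathbb E\big[1_{\mathcal E}\operatorname{dist}(b,\xi)^2\big]. \tag{16}$$
Indeed, the ball about $b$ whose squared radius is five times this expectation has probability at least $3/4-1/5>1/2$. So it meets the first ball and has at least as large a radius.

Let $I'$ have density $\tau$. Define $c_x(S)$ to be such a centre for $c_{I',x}(S)$ conditioned on $S\subset I'$, taken in the group of possible coefficients at $S$.

Let $I$ be an independent set of density $\tau$. Apply (14) to $I$ and to $I'$, with $J=I\cup I'$. It follows that, w.h.p. over $(x,I)$, the event
$$\mathcal E=\{I':|c_{I,x}-c_{I',x}|_{I\cap I'}\le1\}$$
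has probability at least $0.9$. Fix such a pair $(x,I)$.

If $a_T$ are the $\tau$-biased Fourier coefficients of $1_{\mathcal E}$, then
$$\mathbb P(\mathcal E\mid S\subset I')=\sum_{T\subset S}a_T\big((1-\tau)/\tau\big)^{|T|/2}.$$
Let $K$ be the union of the sets $T$ with $|T|\le s$ and $|a_T|>\tau^{s/2}/(10\cdot2^s)$. By Parseval, $|K|\le100s\,4^s\tau^{-s}$. For every $s$-set $S$ disjoint from $K$, the conditional probability above is at least $3/4$. Summing (16) over such $S\subset I$ gives
$$|c_{I,x}-c_x|^2_{I\setminus K}\le20\tau^{-s}\,\mathbb E_{I'}\big[1_{\mathcal E}\,|c_{I,x}-c_{I',x}|^2_{I\cap I'}\big]\le20\tau^{-s}.$$

Obtain $A$ of density $p$ by keeping each element of $I$ with probability $p/\tau$. It meets $K$ with probability at most $|K|p/\tau$, and
$$\mathbb E_A|c_{I,x}-c_x|^2_{A\setminus K}\le20\tau^{-s}(p/\tau)^s.$$
Choose $p_0$ so that both bounds are at most $\eta$ for $p\le p_0$. Together with (14) for $A\subset I$, this proves (15).

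**Step 3: making the coefficients stable.** Put $p=p_0/2$. Let $(x,x')$ be a $(1,p)$-cube with block $B$, and let $A$ be an independent set of density $p$. For $J=A\cup B$ we have $c_{J,x}=c_{J,x'}$. Applying (15) to $(J,x)$ and to $(J,x')$ gives
$$|c_x-c_{x'}|_A=o(1)\quad\text{w.h.p.} \tag{17}$$

We now use Gaussian hashing, as in [DIIM]. Applying $e(\cdot)$ to the entries of $c_x$ indexed by $S\subset A$ gives a vector $b_x$ in a real Euclidean space, with $|b_x-b_z|=|c_x-c_z|_A$. Set
$$\lambda(x)=\lfloor\langle\mathbf g,b_x\rangle+U\rfloor,$$
where $\mathbf g$ is a standard Gaussian vector and $U$ is uniform on $[0,1]$. Given $A$, and writing $r=|c_x-c_z|_A$, we have
$$\mathbb P(\lambda(x)\ne\lambda(z))\le r,\qquad\mathbb P(\lambda(x)=\lambda(z))\le1/r. \tag{18}$$

By (17) and (18), $\mathbb E\operatorname{sens}_p(\lambda)=o(1)$. By (5), there is $\kappa=\kappa(\eta,\tau)>0$ such that w.h.p. the level set of $\lambda$ containing $x$ has measure at least $\kappa$.

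Choose an integer $M$ so large that
$$\frac4{\eta M}+\Big(\frac2{\eta^3M}\Big)^{1/2}\le\eta\kappa.$$
Let $A'$ be a fresh set of density $p/M$. Call a pair $(x,z)$ *bad* if $\mathbb P_{A'}(|c_x-c_z|_{A'}>\eta)>\eta$. This notion does not depend on $\lambda$.

Fix a bad pair, and split $A$ uniformly at random into $A_1,\dots,A_M$. Each event $\{|c_x-c_z|_{A_l}>\eta\}$ has probability greater than $\eta$. Any two of these events have nonpositive covariance. Indeed, the first is increasing in $A_1$, while the conditional probability of the second is decreasing in $A_1$, so Harris's inequality applies.

By Chebyshev's inequality, at least $\eta M/2$ of the events occur, except with probability at most $4/(\eta M)$. In that case $|c_x-c_z|_A^2\ge\eta^3M/2$. So (18) gives $\mathbb P(\lambda(x)=\lambda(z))\le\eta\kappa$ for every bad pair.

In each level set of $\lambda$, choose a random representative according to the conditional measure. Let $x^*$ be the representative of the level set of $x$. For an independent random point $z$,
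$$\mathbb P((x,x^*)\text{ is bad})\le o(1)+\kappa^{-1}\,\mathbb P\big((x,z)\text{ is bad and }\lambda(x)=\lambda(z)\big)=o(1).$$

Let $R_x\in\mathrm{Poly}_s$ have top coefficients $c_{x^*}$ and no lower terms. Using (15) for $A'$, we obtain
$$\mathbb E\operatorname{sens}_p(x\mapsto R_x)=o(1),\qquad|c_{A',x}-\operatorname{top}R_x|_{A'}=o(1)\quad\text{w.h.p.} \tag{19}$$

**Step 4: lowering the degree.** Put $u'(x)=u(x)-R_x(x)$ and $t=p/(sM)$. Generate an $(s,t)$-cube by choosing $x$ and $A'$, and then a fresh $(s,1/s)$-cube $(x_v)$ inside $Q(A',x)$.

Each pair $(x,x_v)$ is a $(1,p/M)$-cube, so w.h.p. $R_{x_v}=R_x$ for all $v$. By (13), w.h.p. $u(x_v)$ is within $o(1)$ of $P_{A',x}(x_v)$ for all $v$. Thus w.h.p. $\partial u'$ is within $o(1)$ of $\partial(P_{A',x}-R_x)$. The latter is $o(1)$ w.h.p., by (19) and Lemma 7(c).

We can therefore fix $\lambda$ and the representatives so that $x\mapsto R_x$ is stable and $\Delta_{s,t}(u')=o(1)$. The induction hypothesis gives a stable map $x\mapsto P'_x\in\mathrm{Poly}_{s-1}$ approximating $u'$. Take $P_x=R_x+P'_x$. ∎

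## 6. Proof of Theorem 2(i)

Let $n'=n|\Sigma|$. Encode $x\in\Sigma^n$ by $\hat x\in\{0,1\}^{n'}$, whose $(i,a)$ entry is 1 exactly when the $i$th coordinate of $x$ is $a$. For any configuration (3), the map $v\mapsto\hat x_v$ is a cube morphism. Hence, for $q\in C^{n'}(X)$, the map $x\mapsto q(\hat x)$ sends every such configuration to a cube of $X$.

**Proposition 9.** *Let $X$ be an $s$-step CFR nilspace, $d=s+1$ and $0<\tau\le1/d$. If $\operatorname{def}_\tau(\varphi)\le\eta$, then there is a stable map $x\mapsto q_x\in C^{n'}(X)$ such that $\rho(\varphi(x),q_x(\hat x))=o(1)$ w.h.p.*

*Proof.* We first show that
$$\operatorname{def}_t(\varphi)=o(1)\quad\text{uniformly for }0<t\le\tau. \tag{20}$$
Lower the $d$ parameters from $\tau$ to $t$ one at a time. Let $a_0,a_2$ be the opposite faces, in direction $j$, of a random cube whose $j$th parameter is $t$. Enlarge its block $I_j$ to a block $J$ of density $\tau$, disjoint from the other blocks. Let $a_1$ be $a_0$ with the coordinates in $J$ replaced by those of a fresh random point.

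Both $(a_0,a_1)$ and $(a_2,a_1)$ are random cubes with $j$th parameter $\tau$. By (N1) and compactness, if their images under $\varphi$ have defect $o(1)$, then so does the image of $(a_0,a_2)$. After $d$ steps we obtain (20).

Now induct on $s$; the case $s=0$ is trivial. Faces of cubes are cubes, so the induction hypothesis applies to $\pi\circ\varphi$. Fix a lift to $X$ of each cube of $X^-$. We obtain a stable map $x\mapsto q'_x\in C^{n'}(X)$ such that, with $\psi(x)=q'_x(\hat x)$, the points $\pi\psi(x)$ and $\pi\varphi(x)$ are w.h.p. within $o(1)$.

By (N2) and compactness, there is $u:\Sigma^n\to Z_s$ such that
$$\rho(\varphi(x),\psi(x)+u(x))=o(1)\quad\text{w.h.p.}$$

Choose $t\le\tau$ witnessing the stability of $q'$. On a $(d,t)$-cube, w.h.p. $q'_{x_v}$ is independent of $v$, and then $(\psi(x_v))_v$ is a cube. By (20), $(\psi(x_v)+u(x_v))_v$ has defect $o(1)$ w.h.p. By (N2) and compactness again, $\partial u$ is w.h.p. within $o(1)$ of zero.

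The group $Z_s$ is a finite product of circles and finite cyclic groups. Applying Proposition 8 to each coordinate of $u$ gives a stable family of $Z_s$-valued polynomials $P_x$ of degree at most $s$, with $P_x(x)$ w.h.p. within $o(1)$ of $u(x)$.

A polynomial $P=\sum_Sc_S$ can be written as $P(y)=z_P(\hat y)$, where
$$z_P(w)=\sum_{|S|\le s}\sum_{a\in\Sigma^S}c_S(a)\prod_{i\in S}w_{i,a_i}.$$
The alternating sums of $z_P$ over $(s+1)$-faces vanish. By (N2), $q_x=q'_x+z_{P_x}$ is a cube, and it has the required properties. ∎

*Proof of Theorem 2(i).* Write $g^{\le D}=\sum_{|S|\le D}g_S$, and enumerate $\mathcal F$. We claim that there is $i$ such that every $f$ with $\Lambda_{d,t}(f)\ge\varepsilon$ satisfies
$$\|(fN)^{\le i}\|_2\ge1/i$$
for some $N(x)=F(q(\hat x))$, where $(X,F)$ is among the first $i$ pairs and $q\in C^{n'}(X)$.

Otherwise, choose a counterexample $f_i$ for each $i$ and apply Proposition 6. Approximate the resulting pair by $(X,F)\in\mathcal F$, with the same nilspace and with uniform error at most $\varepsilon/16$.

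Take $\eta$ small in terms of $\alpha,X,F,\varepsilon$, take $\tau$ from Proposition 6, and apply Proposition 9. This order of choices is legitimate because the errors in Proposition 9 are uniform in $\tau$. We get $t'>0$, independent of $i$, and for most $i$ a map $x\mapsto q_x$ with
$$\mathbb E\,f_i(x)F(q_x(\hat x))\ge\varepsilon/8,\qquad\operatorname{sens}_{t'}(x\mapsto q_x)\le\varepsilon/100.$$

As in the restriction inverse theorems of [BKM], small-set expansion now produces a single global object. Put $E_q=\{x:q_x=q\}$ and $N_q(x)=F(q(\hat x))$.

Replace $q_x$ by $q_{x'}$, where $(x,x')$ is a $(1,t')$-cube. This costs at most $\varepsilon/50$. Then discard the $x'$ that lie in sets $E_q$ of measure less than $\kappa$, where $\kappa^{\gamma(\alpha,t')}=\varepsilon/100$. By (5), this also costs at most $\varepsilon/50$. Hence
$$\sum_{q:\ \mathbb P(E_q)\ge\kappa}\langle T_{t'}(f_iN_q),1_{E_q}\rangle\ge\varepsilon/16 .$$
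There are at most $1/\kappa$ terms, so some $q$ satisfies
$$\kappa\varepsilon/16\le\|T_{t'}(f_iN_q)\|_2\le\|(f_iN_q)^{\le i}\|_2+(1-t')^i.$$
For large $i$ this contradicts the choice of $f_i$, which proves the claim.

Combine the first $i$ pairs into one pair $(X,F)$, and let $L$ be $(fN)^{\le i}$ normalized in $L^2$. This gives (2) with $F(q(\hat x))$ in place of the nilsequence.

Finally, embed $X$ in a nilmanifold $G/\Gamma$ by (N4). Extend $F$ continuously to $G/\Gamma$ with values in $[-1,1]$, and approximate it uniformly by a smooth function. As $\|L\|_2\le1$, a close enough approximation retains half the correlation.

The image of $q$ is a cube $w\mapsto g_0(w)\Gamma$. Each face factor of $g_0$ of codimension $r$ takes values in $G_r$ and, evaluated at $\hat x$, depends on at most $r$ coordinates of $x$. So $g(x)=g_0(\hat x)$ is polynomial. ∎

## 7. The converse and the example

If $|\mathbb E\,hL|\ge\delta$, where $L$ has degree at most $D$ and $\|L\|_2\le1$, then $\|h^{\le D}\|_2\ge\delta$. So, for a random set $J$ of density $1/2$,
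$$\mathbb E_{J,x}\big|\mathbb E_{Q(J,x)}h\big|^2=\langle h,T_{1/2}h\rangle\ge2^{-D}\delta^2. \tag{21}$$

*Proof of Theorem 2(ii).* Put $N(x)=F(g(x)\Gamma)$ and $\delta'=2^{-D}\delta^2$. Take a $(d,1/(2d))$-cube, let $J$ be the union of its blocks, and put $w(x)=\mathbb E_{Q(J,x)}fN$. Then $|w|\le1$, the function $w$ is constant on the cube, and (21) gives
$$\mathbb E\,w(x_0)f(x_0)N(x_0)\ge\delta'.$$

A factor of $g$ that depends on $r$ coordinates depends on at most $r$ of the $v_j$ along the cube. So $(g(x_v)\Gamma)_v$ is a cube of $G/\Gamma$, by (N4).

By (N1) and the Stone–Weierstrass theorem, the function $q\mapsto F(q(0))$ on $C^d(G/\Gamma)$ is within $\delta'/2$ of a finite sum of products $\prod_{v\ne0}F_v(q(v))$ with continuous $F_v$. Substitute this approximation, attach $w$ to a vertex $v\ne0$, and apply (6) and Jensen's inequality. We obtain
$$\delta'/2\le C\,\Lambda_{d,1/(2d)}(f)^{1/2^d},$$
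where $C$ depends only on $d$, $G/\Gamma$, $F$ and $\delta'$. ∎

*Proof of Theorem 3.* Let $G/\Gamma$ be the Heisenberg nilmanifold with its lower central series. Choose $b\in G$ all of whose nonzero powers act uniquely ergodically; horizontal coordinates $\sqrt2,\sqrt3$ will do. Let $F:G/\Gamma\to[-1,1]$ be continuous and nonzero, with mean zero on every orbit of the centre $[G,G]$.

Put $a(j)=F(b^j\Gamma)$ and $f_n(x)=a(|x|)$, where $|x|$ is the Hamming weight. Then $f_n$ is a nilsequence of degree 2, and $\mathbb Ef_n^2\to\int F^2>0$ by unique ergodicity. Theorem 2(ii) gives $\liminf\Lambda_{3,1/6}(f_n)>0$.

Fix $D$. We first show that
$$\sup_{r\in\mathbb Z}\ \sup_{\deg p\le D}\Big|\frac1M\sum_{j<M}a(r+j)e(p(j))\Big|\to0\qquad(M\to\infty), \tag{22}$$
where $p$ ranges over real polynomials.

Fix $\xi\in G/\Gamma$ and $p$. Leibman's theorem [L, Theorem B] gives a modulus and a connected closed subgroup $H\le G\times\mathbb R$ such that, along each residue class, $(b^j\xi,p(j))$ equidistributes in a closed $H$-orbit in $G/\Gamma\times\mathbb T$.

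Each such orbit projects onto $G/\Gamma$, so $H$ projects onto $G$. Hence $H$ contains $[H,H]=[G,G]\times\{0\}$. By the choice of $F$, the averages of $F(b^j\xi)e(p(j))$ tend to zero.

The pairs $(\xi,\,p\bmod1)$ form a compact dynamical system under the shift, and these are the Birkhoff averages of a continuous function on it. Since they tend to zero everywhere, that function has integral zero for every invariant measure. The convergence is therefore uniform, which proves (22).

Next we use a Ramsey argument in the style of Alon and Beigel [AB]. Fix $m$ and $\zeta>0$. We claim that, for $n$ large and any $P$ of degree at most $D$, the cube $\{0,1\}^n$ can be partitioned into $m$-dimensional subcubes on each of which $P$ is within $\zeta$ of a polynomial in $|x|$ of degree at most $D$.

This is trivial for $D=0$. For $D\ge1$, Ramsey's theorem gives a set $I$, of any prescribed size, on which the degree-$D$ coefficients of $P$ are all as close as we like to one value $\theta$. On every subcube with free set $I$, the function $P$ is then within $\zeta/2$ of $\theta\binom{|x_I|}{D}$ plus a function of degree at most $D-1$. Induction on $D$ proves the claim.

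Now suppose that $|\mathbb E f_nLe(P)|\ge\delta$ for arbitrarily large $n$. By (21), $f_ne(P)$ has mean bounded away from zero on some subcube of dimension at least $n/3$. Apply the claim inside that subcube. We find $\delta''>0$ such that, for every $m$, some $r$ and some $p$ of degree at most $D$ satisfy
$$\Big|\sum_j2^{-m}\binom mj\,a(r+j)e(p(j))\Big|\ge\delta''.$$
For fixed $M$, shifting the binomial distribution by at most $M$ changes it in total variation by an amount that tends to 0 as $m\to\infty$. Averaging over these shifts contradicts (22) when $M$ is large. ∎
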